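\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\Dy}{\mathcal{D}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dee}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

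\title[A short proof of the quantitative Duffin--Schaeffer theorem]{A short proof of the almost sharp quantitative Duffin--Schaeffer theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 11J83. Secondary: 11K60}
\keywords{Diophantine approximation, metric number theory, Duffin--Schaeffer conjecture, Mellin transform}

\begin{abstract}
We give a short and self-contained proof of the quantitative Duffin--Schaeffer theorem of Koukoulopoulos, Maynard and Yang, with a smaller error term. Suppose that $\psi:\mathbb{N}\to[0,1/2]$ and that $\Psi(Q)=\sum_{q\leqslant Q}2\varphi(q)\psi(q)/q$ is unbounded. We show that, for almost every $\alpha$, the number of reduced fractions $a/q$ with $q\leqslant Q$ and $|\alpha-a/q|<\psi(q)/q$ differs from $\Psi(Q)$ by at most $\Psi(Q)^{1/2}(\log\Psi(Q))^{3+o(1)}$. The proof uses no GCD graphs, no estimates for greatest common divisors and no sieve bounds. It rests on the fact that, on a suitable average over the dilates $t\psi$, the variance of the number of solutions does not exceed its mean.
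\end{abstract}

\maketitle

\section{Introduction}

Khintchine's theorem \cite{Khintchine} describes how well a typical real number can be approximated by rationals. In its modern form, it says that if $\psi:\N\to[0,1/2]$ is non-increasing, then the inequality
\begin{equation}\label{eq:approx}
\Big|\alpha-\frac aq\Big|<\frac{\psi(q)}{q}
\end{equation}
has infinitely many solutions $(a,q)\in\Z\times\N$ for almost every $\alpha$ or for almost no $\alpha$, according to whether $\sum_q\psi(q)$ diverges or converges. Erd\H os \cite{Erdos} and Schmidt \cite{Schmidt} went on to count the solutions in the divergent case: for almost every $\alpha$, the number of those with $q\le Q$ is eventually $X+O_\eps(X^{1/2}(\log X)^{2+\eps})$, where $X=2\sum_{q\le Q}\psi(q)$ (see \cite[Theorem 4.1]{Harman}).

Duffin and Schaeffer \cite{DS} showed that monotonicity cannot be dropped, and they proposed that for general $\psi$ one should admit only reduced fractions. The relevant quantities are then
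\[
N(\alpha;Q)\coloneqq\#\big\{(a,q)\in\Z\times\N:\ q\le Q,\ \gcd(a,q)=1,\ \eqref{eq:approx}\text{ holds}\big\}
\]
and
\[
\Psi(Q)\coloneqq 2\sum_{q\le Q}\frac{\phi(q)\psi(q)}{q}.
\]
Their conjecture, that $\Psi(Q)\to\infty$ forces $N(\alpha;Q)\to\infty$ for almost every $\alpha$, was proved by Koukoulopoulos and Maynard \cite{KM} by the method of GCD graphs. Aistleitner, Borda and Hauke \cite{ABH} then established that $N(\alpha;Q)\sim\Psi(Q)$ almost everywhere, saving any fixed power of $\log\Psi(Q)$ in the error term. Finally, Koukoulopoulos, Maynard and Yang \cite[Theorem 1]{KMY} proved that
\begin{equation}\label{eq:KMY}
N(\alpha;Q)=\Psi(Q)+O_\eps\big(\Psi(Q)^{1/2+\eps}\big)
\end{equation}
for almost every $\alpha$, every $\eps>0$ and all $Q\ge Q_0(\alpha,\psi)$. As they explain, the exponent $1/2$ is best possible.

The simplest proof of \eqref{eq:KMY} that we know of in the literature combines three papers. It keeps the reduction in \cite{KMY} to three bilinear estimates for pairs of integers with a large common divisor, and it takes these estimates from the work of Hauke-Treuer, Vazquez and Walker \cite{HVW} and of Vazquez \cite{Vazquez}. Following Green and Walker \cite{GW}, these authors replace GCD graphs by a structure theorem for a minimal counterexample.

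The purpose of this paper is to prove \eqref{eq:KMY} without any such bilinear estimates. The only arithmetic we need is M\"obius inversion and the description of the automorphisms of a cyclic group. The argument also replaces $\Psi(Q)^\eps$ by a power of $\log\Psi(Q)$, as in the theorem of Erd\H os and Schmidt.

\begin{theorem}\label{thm:main}
Let $\psi:\N\to[0,1/2]$ be such that $\Psi(Q)\to\infty$. There is a Lebesgue null set $\CB$ with the following property: if $\alpha\in\R\setminus\CB$ and $Q$ is large enough in terms of $\alpha$ and $\psi$, then
\[
\big|N(\alpha;Q)-\Psi(Q)\big|\le \Psi(Q)^{1/2}\big(\log\Psi(Q)\big)^3\log\log\Psi(Q).
\]
In particular, \eqref{eq:KMY} holds for all such $\alpha$ and $Q$ and for every $\eps>0$.
\end{theorem}

\begin{rem*}
To our knowledge, \eqref{eq:KMY} was until now the sharpest estimate valid for all $\psi$; see the recent discussions in \cite{HM,OReilly}. The power of the logarithm in Theorem \ref{thm:main} has not been optimized. Our argument bypasses the bilinear estimates of \cite{KM,KMY,HVW,Vazquez}, which are of independent interest, and we do not reprove them here.
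\end{rem*}

\subsection*{Notation}

We write $\lambda$ for Lebesgue measure, $\mu$ for the M\"obius function and $\{x\}=x-\lfloor x\rfloor$ for the fractional part. Products over $p$ run over primes. We regard a bounded, measurable, $1$-periodic function $Z$ as a random variable on $[0,1]$, so that
\[
\E Z=\int_0^1Z(\alpha)\dee\alpha\qquad\text{and}\qquad \Var(Z)=\E\big[(Z-\E Z)^2\big].
\]
For $q\in\N$, we put
\[
\CF_q\coloneqq\{a/q:\ a\in\Z,\ \gcd(a,q)=1\}.
\]
These sets partition $\Q$, and $\CF_q$ has $\phi(q)$ elements in each half-open interval of length $1$. Implied constants are absolute unless a subscript says otherwise.

\section{Proof outline}\label{sec:outline}

The function $N(\cdot\,;Q)$ is $1$-periodic and has mean $\Psi(Q)$. As in \cite{ABH,KMY}, the main task is to bound its variance.

\begin{theorem}\label{thm:variance}
For every $\psi:\N\to\R_{\ge0}$ and every $Q\in\N$, we have
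\[
\int_0^1\big(N(\alpha;Q)-\Psi(Q)\big)^2\dee\alpha\ll\Psi(Q)\log^3\big(\Psi(Q)+2\big).
\]
\end{theorem}

\begin{rem*}
If $\Psi(Q)\to\infty$, then Theorem \ref{thm:variance} and Chebyshev's inequality show that the set of $\alpha\in[0,1]$ with $N(\alpha;Q)\le\Psi(Q)/2$ has measure tending to $0$. Since $N(\alpha;Q)$ is non-decreasing in $Q$, this proves the Duffin--Schaeffer conjecture for all $\psi:\N\to\R_{\ge0}$, without appeal to a zero-one law.
\end{rem*}

Let $\CA_q$ be the set of $\alpha\in[0,1]$ satisfying \eqref{eq:approx} for some $a$ coprime to $q$. The earlier proofs begin with a sieve bound for each overlap $\lambda(\CA_q\cap\CA_r)$, in the manner of Pollington and Vaughan \cite{PV}. Some overlaps really are much larger than $\lambda(\CA_q)\lambda(\CA_r)$, and most of the work goes into showing that the offending pairs $(q,r)$ are rare.

We do not estimate any individual overlap. Fix $Q$, write $\Psi=\Psi(Q)$, and let $N_t$ be the function $N(\cdot\,;Q)$ formed with $t\psi$ in place of $\psi$, so that $\E N_t=t\Psi$. Our key observation is that
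\begin{equation}\label{eq:outline}
\int_0^\infty\big(\Var(N_t)-t\Psi\big)\frac{\dee t}{t^{2+\sigma}}\le0\qquad(0<\sigma<1).
\end{equation}
In fact, once the term $t\Psi$ has removed the overlap of each interval with itself, \emph{every} pair of denominators $(q,r)$ makes a non-positive contribution to this integral. The contribution is a linear combination, with non-negative coefficients, of the numbers $\zeta(\sigma)\prod_{p|k}(1-p^{-\sigma})$ with $k\,|\,qr$, and $\zeta$ is negative on $(0,1)$.

On the other hand, there are two trivial lower bounds for the integrand. A variance is non-negative, and $N_t^2\ge N_t$ because $N_t$ takes integer values. Hence
\[
\Var(N_t)-t\Psi\ge-\min\{t\Psi,\,t^2\Psi^2\},
\]
and the negative part of the integrand in \eqref{eq:outline} has integral at most $\Psi^{1+\sigma}/(\sigma(1-\sigma))$. By \eqref{eq:outline}, so does its positive part. For large $\Psi$, the choice $\sigma=1/\log\Psi$ gives $\Var(N_t)\ll\Psi\log\Psi$ on average over $t\in[1,2]$.

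It remains to pass from an average over $t$ to the value $t=1$. The same argument bounds the variance of the increments $N_{bt}-N_{at}$ on average over $t$, and a classical maximal inequality then lets us control $N_1$ at the cost of two more logarithms.

\begin{rem*}
Several ingredients have precedents. Averaging over dilates of $\psi$ was introduced to this problem by Beresnevich, Harman, Haynes and Velani \cite{BHHV}, and it was refined by Aistleitner, Lachmann, Munsch, Technau and Zafeiropoulos \cite{ALMTZ}. They bound the average overlap up to a constant factor, over a range of dilations that grows with the denominators, and they therefore need an extra divergence hypothesis. The Mellin transform we compute is a case of M\"untz's formula \cite[\S2.11]{Titchmarsh}. Lastly, the integral in \eqref{eq:outline} is a kind of Riesz energy. Playing an arithmetic upper bound for an energy against a lower bound coming from positivity is a familiar way of proving the equidistribution of points of small height \cite{Bilu,BP,FRL}, where the kernel is logarithmic and the upper bound comes from the product formula.
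\end{rem*}

\section{Structure of the paper}

Section \ref{sec:deduction} contains the standard passage from Theorem \ref{thm:variance} to Theorem \ref{thm:main}. The two facts about reduced fractions that lie behind \eqref{eq:outline} are proved in Section \ref{sec:fractions}. In Section \ref{sec:reduction} we reduce Theorem \ref{thm:variance} to an averaged variance bound (Proposition \ref{prop:average}), and in Section \ref{sec:average} we prove that bound. The proofs do not depend on any of the works cited above.

\section{Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:variance}}\label{sec:deduction}

The argument of this section is well known; compare \cite[Lemma 1.5]{Harman} and \cite[Section 4]{KMY}. We isolate its main step, which goes back to Rademacher and Menshov, because we shall use it again in Section \ref{sec:reduction}. For an integer $J\ge0$, let $\Dy_J$ be the set of pairs $(u,v)=(i2^s,(i+1)2^s)$ with integers $0\le s\le J$ and $0\le i<2^{J-s}$. Then
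\begin{equation}\label{eq:length}
\sum_{(u,v)\in\Dy_J}(v-u)=(J+1)2^J.
\end{equation}

\begin{lemma}[Maximal inequality]\label{lem:maximal}
If $Z_0=0,Z_1,\dots,Z_{2^J}$ are bounded random variables, then
\[
\E\Big[\max_{0\le j\le 2^J}|Z_j-\E Z_j|^2\Big]\le(J+1)\sum_{(u,v)\in\Dy_J}\Var(Z_v-Z_u).
\]
\end{lemma}

\begin{proof}
Put $Y_j=Z_j-\E Z_j$. The binary expansion of $j$ splits $(0,j]$ into at most $J+1$ intervals $(u,v]$ with $(u,v)\in\Dy_J$. By the Cauchy--Schwarz inequality, $Y_j^2\le(J+1)\sum_{(u,v)\in\Dy_J}(Y_v-Y_u)^2$. Now take the maximum over $j$ and integrate.
\end{proof}

We shall also use twice the elementary fact that if $X\le Z\le Y$ pointwise, then
\begin{equation}\label{eq:sandwich}
|Z-\E Z|\le\max\big\{|X-\E X|,\,|Y-\E Y|\big\}+\E Y-\E X.
\end{equation}

\begin{proof}[Deduction of Theorem \ref{thm:main}]
For $j\in\Z_{\ge0}$, let $Q_j$ be the least non-negative integer with $\Psi(Q_j)\ge j$, and set $Z_j=N(\cdot\,;Q_j)$. Each summand of $\Psi$ is at most $1$, so $j\le\E Z_j<j+1$. For $u<v$, the difference $Z_v-Z_u$ is the counting function attached to the restriction of $\psi$ to $(Q_u,Q_v]$, and its mean is at most $2(v-u)$. Theorem \ref{thm:variance} thus gives $\Var(Z_v-Z_u)\ll(v-u)J^3$ whenever $J\ge2$ and $(u,v)\in\Dy_J$. By Lemma \ref{lem:maximal} and \eqref{eq:length}, the function
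\[
R_J\coloneqq\max_{0\le j\le2^J}|Z_j-\E Z_j|
\]
satisfies $\E R_J^2\ll2^JJ^5$. Consequently, the series $\sum_{J\ge2}R_J^2/(2^JJ^6\log^2J)$ has finite integral over $[0,1]$. By periodicity, it converges outside a null set $\CB\subset\R$, and so
\[
R_J(\alpha)=o\big(2^{J/2}J^3\log J\big)\quad\text{as }J\to\infty,\quad\text{for each }\alpha\notin\CB.
\]
Given a large $Q$, define $J$ by $2^{J-1}\le\Psi(Q)<2^J$. Then $Q_j\le Q<Q_{j+1}$ for some $j<2^J$, whence $Z_j\le N(\cdot\,;Q)\le Z_{j+1}$. By \eqref{eq:sandwich}, we have $|N(\alpha;Q)-\Psi(Q)|\le R_J(\alpha)+2$, and the theorem follows.
\end{proof}

\section{Auxiliary lemmas on reduced fractions}\label{sec:fractions}

Our first lemma says that the number of ways of writing a rational as a difference of elements of $\CF_r$ and $\CF_q$, up to integer translation, depends only on its denominator. Explicit expressions for these multiplicities underlie the overlap estimates of \cite{PV,ABH,KMY}, but we will not need them.

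\begin{lemma}[Differences of reduced fractions]\label{lem:differences}
Let $q,r\in\N$. There are integers $m_{q,r}(k)\ge0$, indexed by the divisors $k$ of $qr$, such that
\begin{equation}\label{eq:differences}
\sum_{x\in\CF_q\cap[0,1)}\ \sum_{y\in\CF_r}g(y-x)=\sum_{k|qr}m_{q,r}(k)\sum_{z\in\CF_k}g(z)
\end{equation}
for every $g:\R\to\R$ of bounded support. Moreover, $\sum_{k|qr}m_{q,r}(k)\phi(k)=\phi(q)\phi(r)$.
\end{lemma}

\begin{proof}
A rational lies in $\CF_k$ exactly when its class in $\Q/\Z$ has order $k$. The left-hand side of \eqref{eq:differences} therefore equals $\sum_{z\in(qr)^{-1}\Z}m(z)g(z)$, where $m(z)$ counts the elements $x$ of the cyclic group $H=(qr)^{-1}\Z/\Z$ such that $x$ has order $q$ and $x+z$ has order $r$. Automorphisms preserve orders, so $m$ is invariant under the automorphisms of $H$. These act transitively on the elements of any given order $k$, because reduction $(\Z/qr\Z)^\times\to(\Z/k\Z)^\times$ is surjective. Hence $m$ takes a constant value $m_{q,r}(k)$ on $\CF_k$, which proves \eqref{eq:differences}. For the last claim, let $g$ be the indicator function of $[0,1)$.
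\end{proof}

Next, for a continuous and compactly supported function $w:\R\to\R$, and for $k\in\N$ and $t>0$, we compare a sum over $\CF_k$ with its expected size by setting
\[
\Delta_k(w;t)\coloneqq\sum_{z\in\CF_k\setminus\{0\}}w(z/t)-t\phi(k)\int_\R w(z)\dee z.
\]
This quantity can have either sign. Its Mellin transform, however, has a definite sign when $w\ge0$.

\begin{lemma}[The error is non-positive on average]\label{lem:Mellin}
Let $w:\R\to\R_{\ge0}$ be continuous, piecewise linear and compactly supported. For all $k\in\N$ and $\sigma\in(0,1)$, we have
\[
\int_0^\infty\Delta_k(w;t)\frac{\dee t}{t^{1+\sigma}}\le0,
\]
and the integral converges absolutely.
\end{lemma}

\begin{proof}
We begin with $k=1$, in which case $\CF_1=\Z$. Put $f(z)=w(z)+w(-z)$. Writing $f(n/t)=-\int_{n/t}^\infty f'(z)\dee z$ in the sum, and integrating by parts in the integral, we obtain
\[
\Delta_1(w;t)=\sum_{n\ge1}f(n/t)-t\int_0^\infty f(z)\dee z
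=\int_0^\infty\big(-\lfloor tz\rfloor+tz\big)f'(z)\dee z=\int_0^\infty\{tz\}f'(z)\dee z.
\]
For $z>0$ we have $\int_0^\infty\{tz\}t^{-1-\sigma}\dee t=c_\sigma z^\sigma$, where $c_\sigma=\int_0^\infty\{u\}u^{-1-\sigma}\dee u$. This constant is positive, and it is finite because $\{u\}\le\min\{u,1\}$. As $f'$ is bounded and compactly supported, the resulting double integral converges absolutely. Fubini's theorem and another integration by parts give
\begin{equation}\label{eq:k=1}
\int_0^\infty\Delta_1(w;t)\frac{\dee t}{t^{1+\sigma}}
=c_\sigma\int_0^\infty z^\sigma f'(z)\dee z
=-\sigma c_\sigma\int_0^\infty z^{\sigma-1}f(z)\dee z\le0.
\end{equation}
(In fact $-\sigma c_\sigma=\zeta(\sigma)$, and \eqref{eq:k=1} is M\"untz's formula.)

Now let $k$ be arbitrary. The sets $\CF_\ell$ with $\ell\,|\,k$ partition $k^{-1}\Z$, and $\sum_{\ell|k}\phi(\ell)=k$. Hence $\sum_{\ell|k}\Delta_\ell(w;t)=\Delta_1(w;kt)$, and M\"obius inversion yields
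\[
\Delta_k(w;t)=\sum_{\ell|k}\mu(k/\ell)\,\Delta_1(w;\ell t).
\]
Rescaling $t$ in each of these finitely many terms, we find that
\[
\int_0^\infty\Delta_k(w;t)\frac{\dee t}{t^{1+\sigma}}
=\Big(\sum_{\ell|k}\mu(k/\ell)\,\ell^{\sigma}\Big)\int_0^\infty\Delta_1(w;t)\frac{\dee t}{t^{1+\sigma}},
\]
with absolute convergence. The sum in parentheses equals $k^\sigma\prod_{p|k}(1-p^{-\sigma})>0$, so the lemma follows from \eqref{eq:k=1}.
\end{proof}

\section{Reduction to an averaged variance bound}\label{sec:reduction}

In order to treat increments of the counting function, we allow more general targets than intervals centred at the fractions. Let each of $\CI_1,\dots,\CI_Q\subset\R$ be a finite, possibly empty, union of bounded intervals. For $t>0$, define
\begin{equation}\label{eq:M}
M_t(\alpha)\coloneqq\sum_{q\le Q}\#\{x\in\CF_q:\ \alpha\in x+t\CI_q\}
\qquad\text{and}\qquad
W\coloneqq\sum_{q\le Q}\phi(q)\lambda(\CI_q).
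\end{equation}
The function $M_t$ is bounded, integer-valued and $1$-periodic. Grouping together the integer translates of each $x$ shows that $\E M_t=tW$.

\begin{proposition}[Variance on average over dilations]\label{prop:average}
With the notation \eqref{eq:M}, we have
\[
\int_1^2\Var(M_t)\dee t\ll W\log(W+2).
\]
\end{proposition}

\begin{proof}[Deduction of Theorem \ref{thm:variance} from Proposition \ref{prop:average}]
Write $\Psi=\Psi(Q)$ and $L=\log(\Psi+2)$. For $\theta\ge0$, let $N_\theta$ be the function $N(\cdot\,;Q)$ formed with $\theta\psi$ in place of $\psi$. Then $N_\theta$ is non-decreasing in $\theta$, with $N_0=0$ and $\E N_\theta=\theta\Psi$. We must show that $\Var(N_1)\ll\Psi L^3$.

Let $J\ge0$ be the least integer with $4^J\ge\Psi$, and put $h=2^{-J}$. Thus $J+1\ll L$ and $h\Psi\le\Psi^{1/2}$. If $(u,v)\in\Dy_J$, then $N_{tvh}-N_{tuh}$ is the function $M_t$ attached to the sets
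\[
\CI_q=\Big\{z\in\R:\ uh\,\frac{\psi(q)}q\le|z|<vh\,\frac{\psi(q)}q\Big\},
\]
for which $W=(v-u)h\Psi\le\Psi$. Proposition \ref{prop:average} and \eqref{eq:length} therefore imply that
\[
\int_1^2\sum_{(u,v)\in\Dy_J}\Var(N_{tvh}-N_{tuh})\dee t\ll h\Psi L\sum_{(u,v)\in\Dy_J}(v-u)\ll\Psi L^2.
\]
Fix a $t\in[1,2]$ at which the integrand is $O(\Psi L^2)$, and apply Lemma \ref{lem:maximal} to $Z_j=N_{tjh}$. It shows that $R\coloneqq\max_{0\le j\le2^J}|Z_j-\E Z_j|$ satisfies $\E R^2\ll\Psi L^3$.

Since $t\ge1$, there is an integer $0\le j<2^J$ with $tjh\le1\le t(j+1)h$, and then $Z_j\le N_1\le Z_{j+1}$. By \eqref{eq:sandwich},
\[
|N_1-\Psi|\le R+th\Psi\le R+2\Psi^{1/2}.
\]
Squaring and integrating gives $\Var(N_1)\ll\Psi L^3$, as required.
\end{proof}

\section{Proof of Proposition \ref{prop:average}}\label{sec:average}

Since $\E M_t=tW$, we have
\begin{equation}\label{eq:G}
G(t)\coloneqq\Var(M_t)-tW=\E\big[M_t(M_t-1)\big]-t^2W^2.
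\end{equation}
We first express $G$ in terms of the quantities $\Delta_k$. For $q,r\le Q$, let
\[
w_{q,r}(z)\coloneqq\lambda\big(\CI_q\cap(z+\CI_r)\big).
\]
This function is non-negative, continuous, piecewise linear and compactly supported, and its integral over $\R$ is $\lambda(\CI_q)\lambda(\CI_r)$.

The sets $\CF_q$ are disjoint. Hence $M_t(\alpha)(M_t(\alpha)-1)$ is the number of ordered pairs of \emph{distinct} rationals $x\in\CF_q$ and $y\in\CF_r$, with $q,r\le Q$, for which $\alpha\in(x+t\CI_q)\cap(y+t\CI_r)$. This intersection has measure $t\,w_{q,r}((y-x)/t)$. We integrate over $\alpha\in[0,1]$, grouping together the pairs $(x+n,y+n)$ with $n\in\Z$. We then apply Lemma \ref{lem:differences}, taking $g(z)=w_{q,r}(z/t)$ for $z\ne0$ and $g(0)=0$. This gives
\begin{align*}
\E\big[M_t(M_t-1)\big]
&=t\sum_{q,r\le Q}\ \sum_{x\in\CF_q\cap[0,1)}\ \sum_{y\in\CF_r\setminus\{x\}}w_{q,r}\Big(\frac{y-x}t\Big)\\
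&=t\sum_{q,r\le Q}\ \sum_{k|qr}m_{q,r}(k)\sum_{z\in\CF_k\setminus\{0\}}w_{q,r}(z/t).
\end{align*}
By the last assertion of Lemma \ref{lem:differences}, we also have
\[
t^2W^2=t\sum_{q,r\le Q}\ \sum_{k|qr}m_{q,r}(k)\cdot t\phi(k)\int_\R w_{q,r}(z)\dee z.
\]
Subtracting, we arrive at the identity
\[
G(t)=t\sum_{q,r\le Q}\ \sum_{k|qr}m_{q,r}(k)\,\Delta_k(w_{q,r};t).
\]
The sum is finite, and its coefficients $m_{q,r}(k)$ are non-negative and independent of $t$. Lemma \ref{lem:Mellin} thus shows that
\begin{equation}\label{eq:key}
\int_0^\infty G(t)\frac{\dee t}{t^{2+\sigma}}\le0\qquad(0<\sigma<1),
\end{equation}
the integral being absolutely convergent.

We split this integral at a point $T>0$. For $t\ge T$, we write $G(t)=\Var(M_t)-tW$. For $t<T$, we use the bound $G(t)\ge-t^2W^2$, which follows from \eqref{eq:G} because $M_t$ is integer-valued. Then \eqref{eq:key} yields
\[
\int_T^\infty\Var(M_t)\frac{\dee t}{t^{2+\sigma}}
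\le W\int_T^\infty\frac{\dee t}{t^{1+\sigma}}+W^2\int_0^T\frac{\dee t}{t^{\sigma}}
=WT^{-\sigma}\Big(\frac1\sigma+\frac{WT}{1-\sigma}\Big).
\]
Choose $T=1/(W+8)$ and $\sigma=1/\log(W+8)$, so that $T<1$, $WT<1$, $\sigma<1/2$ and $T^{-\sigma}=e$. The integrand on the left is non-negative, and $t^{2+\sigma}\le8$ on $[1,2]$. We conclude that
\[
\int_1^2\Var(M_t)\dee t\le8eW\big(\log(W+8)+2\big).
\]
This proves Proposition \ref{prop:average}, and with it Theorems \ref{thm:variance} and \ref{thm:main}. \qed

\begin{rem*}
The variance bound of \cite[Theorem 2]{KMY} has the form $\Var(N_1)\le\Psi+O_\eps(\Psi^{1+\eps})$, in the notation of Section \ref{sec:reduction}. For $\Psi\ge1/2$ it follows from Theorem \ref{thm:variance}. For $0<\Psi<1/2$ and $0<\eps<1$, it follows directly from \eqref{eq:key} with $M_t=N_t$ and $\sigma=\eps$. Indeed, $P(t)=\E[N_t(N_t-1)]$ is non-negative and non-decreasing. Using $G(t)=P(t)-t^2\Psi^2$ for $t\le1/\Psi$ and $G(t)\ge-t\Psi$ for $t>1/\Psi$, we get
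\[
\frac{P(1)}8\le\int_0^{1/\Psi}P(t)\frac{\dee t}{t^{2+\eps}}\le\frac{\Psi^{1+\eps}}{\eps(1-\eps)},
\]
and it remains to note that $\Var(N_1)\le\Psi+P(1)$.
\end{rem*}

\begin{thebibliography}{99}

\bibitem{ABH}
C. Aistleitner, B. Borda and M. Hauke, \emph{On the metric theory of approximations by reduced fractions: a quantitative Koukoulopoulos--Maynard theorem}. Compos. Math. 159 (2023), 207--231.

\bibitem{ALMTZ}
C. Aistleitner, T. Lachmann, M. Munsch, N. Technau and A. Zafeiropoulos, \emph{The Duffin--Schaeffer conjecture with extra divergence}. Adv. Math. 356 (2019), 106808.

\bibitem{BP}
M. Baker and C. Petsche, \emph{Global discrepancy and small points on elliptic curves}. Int. Math. Res. Not. (2005), no. 61, 3791--3834.

\bibitem{BHHV}
V. Beresnevich, G. Harman, A. Haynes and S. Velani, \emph{The Duffin--Schaeffer conjecture with extra divergence II}. Math. Z. 275 (2013), 127--133.

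\bibitem{Bilu}
Yu. Bilu, \emph{Limit distribution of small points on algebraic tori}. Duke Math. J. 89 (1997), 465--476.

\bibitem{DS}
R. J. Duffin and A. C. Schaeffer, \emph{Khintchine's problem in metric Diophantine approximation}. Duke Math. J. 8 (1941), 243--255.

\bibitem{Erdos}
P. Erd\H os, \emph{Some results on diophantine approximation}. Acta Arith. 5 (1959), 359--369.

\bibitem{FRL}
C. Favre and J. Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}. Math. Ann. 335 (2006), 311--361.

\bibitem{GW}
B. Green and A. Walker, \emph{Extremal problems for GCDs}. Combin. Probab. Comput. 30 (2021), 922--929.

\bibitem{Harman}
G. Harman, \emph{Metric number theory}. Clarendon Press, Oxford, 1998.

\bibitem{HM}
M. Hauke-Treuer and M. Munsch, \emph{Diophantine approximation with restricted denominators, metric gaps, and GCD sums of rough numbers}. arXiv:2611.41149.

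\bibitem{HVW}
M. Hauke-Treuer, S. Vazquez and A. Walker, \emph{Proving the Duffin--Schaeffer conjecture without GCD graphs}. arXiv:2404.15123.

\bibitem{Khintchine}
A. Khintchine, \emph{Einige S\"atze \"uber Kettenbr\"uche, mit Anwendungen auf die Theorie der Diophantischen Approximationen}. Math. Ann. 92 (1924), 115--125.

\bibitem{KM}
D. Koukoulopoulos and J. Maynard, \emph{On the Duffin--Schaeffer conjecture}. Ann. of Math. (2) 192 (2020), 251--307.

\bibitem{KMY}
D. Koukoulopoulos, J. Maynard and D. Yang, \emph{An almost sharp quantitative version of the Duffin--Schaeffer conjecture}. arXiv:2404.14628.

\bibitem{OReilly}
C. O'Reilly, \emph{Quantitative results on the $k$-dimensional Duffin--Schaeffer conjecture}. arXiv:2602.20056.

\bibitem{PV}
A. D. Pollington and R. C. Vaughan, \emph{The $k$-dimensional Duffin and Schaeffer conjecture}. Mathematika 37 (1990), 190--200.

\bibitem{Schmidt}
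W. M. Schmidt, \emph{A metrical theorem in diophantine approximation}. Canad. J. Math. 12 (1960), 619--631.

\bibitem{Titchmarsh}
E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}. Second edition, revised by D. R. Heath-Brown. Clarendon Press, Oxford, 1986.

\bibitem{Vazquez}
S. Vazquez, \emph{Almost-sharp quantitative Duffin--Schaeffer without GCD graphs}. arXiv:2409.10386.

\end{thebibliography}

\end{document}
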